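# Uniformly bounded orthonormal bases of spectral subspaces on every compact manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burq and Lebeau showed that on a compact Riemannian manifold, the span of the eigenfunctions with frequencies in $(\lambda,\lambda+W]$ has orthonormal bases bounded by $C\sqrt{\log\lambda}$. We remove the logarithm on every closed manifold as soon as $W\ge(\log\lambda)^2\log\log\lambda$. The main tool is a general theorem: every $n$-dimensional subspace of $\ell^2$ has an orthonormal basis with all entries $O(n^{-1/2})$. This theorem also gives uniformly bounded orthonormal bases of holomorphic sections for the powers of any positive line bundle.

## 1. Introduction

Let $(M,g)$ be a smooth compact connected Riemannian manifold without boundary, of dimension $d\ge2$. Let $(e_k)$ be a real orthonormal eigenbasis, $-\Delta e_k=\omega_k^2e_k$. For an interval $I$, let $E_I$ be the real span of the $e_k$ with $\omega_k\in I$. A real orthonormal basis of $E_I$ is also an orthonormal basis of its complexification.

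### Known results

Burq and Lebeau [BL, Théorèmes 1, 2] proved that a uniformly random unit vector of $E_{(\lambda,\lambda+W]}$, with $W_0\le W\le C\lambda$, satisfies
$$\mathbb P(\|u\|_\infty>t)\le C\lambda^{c_1}e^{-c_2t^2}.$$
Hence this space has orthonormal bases with
$$\max_j\|u_j\|_\infty\le C\sqrt{\log\lambda}.\tag{1}$$
They obtained the same bound for spherical harmonics [BL, Théorème 7]. For random vectors the order $\sqrt{\log\lambda}$ is exact [BL, Théorème 5]; see also [CH]. So (1) cannot be improved with the uniform measure.

The logarithm has since been removed on round spheres.

* He, Wang, Zhang and Zhu [HWZZ] constructed uniformly bounded orthonormal bases of each eigenspace of $S^d$, $d\ge3$.
* Dai and Ran [DR] did so independently for odd $d$. For even $d$, including $d=2$, they treated the sum of the eigenspaces of degrees $k$ and $k+2$.

There is a parallel problem for the spaces $H^0(X,\mathcal L^k)$ of holomorphic sections. For homogeneous polynomials, that is $X=\mathbb{CP}^m$, bounded bases were found by Bourgain [Bo] for $m\le2$ and in [GFR], [WZZ] for all $m$. For general $X$, Shiffman [Sh] found bounded orthonormal systems spanning a positive proportion of the space. Marzo and Ortega-Cerdà [MO] reached the proportion $1-\epsilon$, with a bound depending on $\epsilon$.

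To my knowledge, (1) has remained the best bound on a general Riemannian manifold, even for the dyadic spaces $E_{(\lambda,2\lambda]}$.

### New results

**Theorem 1.** *There is $C=C(M,g)$ such that for all $\lambda\ge16$ and $W=s\log\lambda$ with $s\ge1$, the space $E_{(\lambda,\lambda+W]}$ has a real orthonormal basis with*
$$\max_j\|u_j\|_\infty\le C\Big(1+\frac{\log 2s}{s}\,\log\lambda\Big)^{1/2}.$$
*In particular,*
$$W\ge(\log\lambda)^2\log\log\lambda\quad\Longrightarrow\quad\max_j\|u_j\|_\infty\le C'(M,g).$$
*The spaces $E_{[0,\lambda]}$ also have orthonormal bases bounded independently of $\lambda$.*

No symmetry, curvature or dynamical assumption is made. The theorem improves (1) whenever $W/\log\lambda\to\infty$. A constant bound is optimal, since $\|u\|_\infty\ge\operatorname{vol}(M)^{-1/2}\|u\|_2$.

There is also a probabilistic reading. Choose $j$ and a sign uniformly at random. The unit vector $\pm u_j$ has the same mean and covariance as the Burq–Lebeau random wave. In the range above it satisfies $\mathbb P(\|u\|_\infty>C')=0$.

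**Theorem 2.** *Let $H$ be a real or complex Hilbert space of dimension $n$, and let $0<\sigma\le1$. Let $(v_i)$ be a finite or countable family in $H$ with*
$$|v_i|\le\sigma,\qquad\sum_i|\langle u,v_i\rangle|^2\le|u|^2\quad(u\in H).\tag{2}$$
*Then $H$ has an orthonormal basis $(u_j)$ such that, with an absolute constant $C$,*
$$|\langle u_j,v_i\rangle|\le C\sigma\sqrt{\frac{\log(2/\sigma)}{n}}\qquad\text{for all }i,j.$$

The statement about $\ell^2$ in the abstract is the case $\sigma=1$, with $v_i$ the projections of the coordinate vectors. Finding one such flat vector is a problem of Spencer–Gluskin type [Sp], [Gl]. Theorem 2 produces a complete orthonormal basis of them.

**Theorem 3.** *Let $\mathcal L$ be a positive Hermitian holomorphic line bundle on a compact Kähler manifold $X$. The spaces $H^0(X,\mathcal L^k)$ have orthonormal bases that are bounded in sup norm uniformly in $k$.*

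Theorem 1 gives no gain for $W=O(\log\lambda)$. On round spheres, [HWZZ] and [DR] treat narrower windows than ours. The problem for single eigenspaces of $S^2$ is not settled here.

### Method and credit

Lemma 4 is a version of the mixing device of Olevskii and Ovsepian–Pełczyński [OP]. Lemma 5 uses a truncated density with bounded Fisher information; related densities appear in recent work on vector balancing [GFL], [AS]. For thin windows we combine WKB solutions, Landau's concentration operators [La] and Ehrenpreis cutoffs. The plan of exhausting the reproducing kernel pointwise, and then completing the system, is also used on spheres in [HWZZ] and [DR].

## 2. Mixing orthogonal subspaces

Consider an inner product space with an additional seminorm $\|\cdot\|$. For a finite-dimensional subspace $F$ put
$$\beta(F)=\sqrt{\dim F}\ \min_{(u_j)}\max_j\|u_j\|,\qquad\beta(\{0\})=0,$$
where the minimum is over orthonormal bases of $F$. A minimizing basis is called *optimal*. For spaces of functions or sections, the seminorm is the sup norm.

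**Lemma 4.** *For an orthogonal sum, $\beta(F_1\oplus\dots\oplus F_r)\le23\sum_k\beta(F_k)$.*

*Proof.* We use two operations.

*Splitting.* If $F'$ is spanned by part of an optimal basis of $F$, then $\beta(F')\le(\dim F'/\dim F)^{1/2}\beta(F)$. By the binary expansion of $\dim F$, we can therefore split $F$ into spaces whose dimensions are powers of two and whose $\beta$'s add up to at most $4\beta(F)$.

*Merging.* If $F\perp F'$ have equal dimension, the basis $(u_j\pm u_j')/\sqrt2$ shows that $\beta(F\oplus F')\le\beta(F)+\beta(F')$.

Let $S=\sum\beta(F_k)$ and $N=\sum\dim F_k$. Split every $F_k$, then merge until all dimensions are distinct. We obtain spaces $G_0,\dots,G_q$ with $\sum\beta(G_i)\le4S$ and $\dim G_0=2^a>N/2$. If $N$ is a power of two, then $q=0$, which proves that case with constant $4$.

In general, let $G'$ be spanned by $2^a-\sum_{i\ge1}\dim G_i$ vectors of an optimal basis of $G_0$. The space $G'\oplus G_1\oplus\dots\oplus G_q$ has dimension $2^a$. By the case just proved, it has an orthonormal basis with seminorms at most $16S2^{-a/2}$. The unused basis vectors of $G_0$ obey the same bound. Finally, $16\sqrt2<23$. ∎

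## 3. Proof of Theorem 2

Use the seminorm $\|u\|=\sup_i|\langle u,v_i\rangle|$. Taking the trace in (2) gives $\sum|v_i|^2\le n$. Vectors with $|v_i|\le\sigma/\sqrt n$ may be discarded, so we assume the family is finite. Condition (2) is preserved when the $v_i$ are projected onto a subspace. Put
$$t=t(\sigma)=C_0\,\sigma\sqrt{\log(2/\sigma)},$$
where $C_0$ is a large absolute constant.

**Lemma 5.** *If $n$ exceeds an absolute constant, there is a random unit vector $u\in H$ with*
$$\|u\|\le\frac{4t}{\sqrt n}\ \text{ almost surely},\qquad\mathbb E|\langle u,v\rangle|^2\ge\frac{|v|^2}{8n}\ \text{ for every }v\in H.$$

*Proof.* The complex case follows from the real case in dimension $2n$, applied to the family $(v_i,\sqrt{-1}\,v_i)$. So let $H$ be real.

Let $f(x)=\big(1-(|x|-1)_+^3\big)_+^3$. This function is even, $C^2$ and log-concave. It equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. On $(-2,2)$ write $f=e^{-\psi}$; then $\psi''f$ and $\psi'^2f$ are bounded. Let $\xi$ be a random vector with density proportional to
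$$e^{-\Phi(\xi)}=e^{-|\xi|^2/2}\prod_if(\langle\xi,v_i\rangle/t).$$

By Prékopa's theorem, marginals of log-concave functions are log-concave. So for $v_i\neq0$ the density of $\langle\xi,v_i\rangle$ has the form $e^{-x^2/2|v_i|^2}f(x/t)q_i(x)$, with $q_i$ even and log-concave. In particular $q_i$ is nonincreasing in $|x|$. Compare $q_i$ with $q_i(t)$ on $\{|x|>t\}$ and on $\{|x|\le t\}$. With $Z$ a standard Gaussian variable, this gives
$$\mathbb E\,\psi''(\langle\xi,v_i\rangle/t)\le C\,\frac{\mathbb P(|Z|>t/\sigma)}{\mathbb P(|Z|\le t/\sigma)}\le C'(\sigma/2)^{C_0^2/2}\le t^2$$
for $C_0$ large.

The density is $C^2$ and decays rapidly together with its derivatives. Integration by parts and (2) give
$$\mathbb E(\partial_v\Phi)^2=\mathbb E\,\partial_v^2\Phi\le|v|^2+\sum_i\langle v,v_i\rangle^2\le2|v|^2,\qquad\mathbb E[\langle\xi,v\rangle\,\partial_v\Phi]=|v|^2.$$
By Cauchy–Schwarz (the Cramér–Rao argument), $\mathbb E\langle\xi,v\rangle^2\ge|v|^2/2$.

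For any $v\ne0$, the density of $\langle\xi,v\rangle$ is $e^{-x^2/2|v|^2}$ times a nonincreasing function of $|x|$. Hence $\mathbb E\langle\xi,v\rangle^2\le|v|^2$ and $\mathbb E\langle\xi,v\rangle^4\le3|v|^4$. In particular $n/2\le\mathbb E|\xi|^2\le n$.

A probability measure with log-concave density relative to the standard Gaussian satisfies $\operatorname{Var}\varphi\le\mathbb E|\nabla\varphi|^2$ [BrL]. Thus $\operatorname{Var}|\xi|^2\le4n$, and the event $\mathcal A=\{n/4\le|\xi|^2\le2n\}$ fails with probability at most $64/n$. For large $n$,
$$\mathbb E[\langle\xi,v\rangle^2\mathbf 1_{\mathcal A}]\ge\big(\tfrac12-\sqrt{192/n}\big)|v|^2\ge\tfrac14|v|^2.$$
Take $u=\xi/|\xi|$, conditioned on $\mathcal A$. ∎

The lower bound on the covariance lets us remove flat vectors while shortening all the $v_i$ at once. Put $\gamma=\sqrt{0.99}$, and write $P_F$ for the orthogonal projection onto $F$.

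**Lemma 6.** *There is an absolute constant $n_1$ such that:*

*(a) If $n\ge\max(n_1,1/\sigma)$, there is an orthogonal splitting $H=F\oplus H'$ with $F\ne\{0\}$, $\beta(F)\le4t$, and $|P_{H'}v_i|\le\gamma\sigma$ for all $i$.*

*(b) If $n<\max(n_1,1/\sigma)$, then $\beta(H)\le Ct$.*

*Proof.* (a) Let $k=\lfloor n/2\rfloor$ and $H_0=H$. For $j=1,\dots,k$, draw $u_j\in H_{j-1}$ by Lemma 5, applied to the projected family with the same $\sigma$. Put $H_j=H_{j-1}\cap u_j^\perp$. Let $F$ be the span of the $u_j$ and $H'=H_k$. Then $\|u_j\|^2\le b:=32t^2/n$, so $\beta(F)\le4t$.

Fix $i$, and put $X_j=|P_{H_j}v_i|^2$ and $D_j=X_{j-1}-X_j=|\langle u_j,v_i\rangle|^2$. Then $0\le D_j\le b$, and the conditional expectation of $D_j$ given the past is at least $X_{j-1}/(8n)$. Since $e^{-x}\le1-x/2$ on $[0,1]$, successive conditioning gives
$$\mathbb E\exp\Big(\frac1b\sum_{j\le k}\Big(\frac{X_{j-1}}{16n}-D_j\Big)\Big)\le1.$$
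If $X_k>0.99\sigma^2$, then $\sum X_{j-1}/(16n)\ge0.02\sigma^2$ and $\sum D_j\le0.01\sigma^2$. Using $1/\sigma\le n$, we get
$$\mathbb P(X_k>\gamma^2\sigma^2)\le e^{-\sigma^2/(100b)}\le e^{-cn/\log 2n}.$$
At most $2n/\sigma^2\le2n^3$ indices have $|v_i|>\gamma\sigma$. A union bound proves (a) for $n_1$ large.

(b) A uniformly random unit vector satisfies $\mathbb P(|\langle u,v\rangle|>r/\sqrt n)\le2e^{-cr^2/|v|^2}$. If $|v|\le\sigma$ and $cr^2\ge\sigma^2$, this is at most $2|v|^2\sigma^{-2}e^{-cr^2/\sigma^2}$. So a Haar-random basis has $\max\|u_j\|>r/\sqrt n$ with probability at most $2n^2\sigma^{-2}e^{-cr^2/\sigma^2}$. Since $n\le n_1/\sigma$, this is less than $1$ for $r=Ct$ with $C$ large. ∎

Apply Lemma 6(a) to $H$, then to $H'$ with $\gamma\sigma$ in place of $\sigma$, and so on, until case (b) occurs. This gives an orthogonal decomposition $H=\bigoplus_lF_l$ with $\beta(F_l)\le Ct(\gamma^l\sigma)$. By Lemma 4,
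$$\beta(H)\le C\sum_{l\ge0}t(\gamma^l\sigma)\le C't(\sigma).$$
This proves Theorem 2. ∎

## 4. Sampling, and proof of Theorem 3

Let $F$ be a finite-dimensional space of functions or sections. Suppose linear functionals $\varphi_i$ on $F$ satisfy
$$\|u\|_\infty\le C\sup_i|\varphi_i(u)|,\qquad\sum_i|\varphi_i(u)|^2\le B\|u\|_2^2,\qquad|\varphi_i(u)|^2\le\kappa\|u\|_2^2.$$
Apply Theorem 2 to the $\varphi_i/\sqrt B$, with $\sigma=1$ and with $\sigma^2=\min(1,\kappa/B)$. We obtain
$$\beta(F)^2\le C'B,\qquad\beta(F)^2\le C'\kappa\log(2+B/\kappa).\tag{3}$$

**Proof of Theorem 3.** Let $m=\dim_{\mathbb C}X$. Around each point choose holomorphic coordinates $z$ and a holomorphic frame $e$ with $\log|e|=O(|z|^2)$, uniformly in the point. A section $u=fe^{\otimes k}$ has $|u|\asymp|f|$ on a ball of radius comparable to $k^{-1/2}$.

Let $(x_i)$ be a maximal $ck^{-1/2}$-separated set, with $c$ small. Cauchy's estimate near a maximum point of $|u|$ gives $\|u\|_\infty\le C\max_i|u(x_i)|$. The sub-mean inequality on disjoint balls gives $\sum_i|u(x_i)|^2\le Ck^m\|u\|_2^2$. By (3), $\beta(H^0(X,\mathcal L^k))^2\le Ck^m$. Since $\dim H^0(X,\mathcal L^k)\ge ck^m$ for large $k$, the theorem follows. ∎

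For a finite-dimensional space $F$ of continuous functions on $M$, with orthonormal basis $(f_j)$, put
$$K_F(x)=\sum_j|f_j(x)|^2=\sup\{|f(x)|^2:f\in F,\ \|f\|_2\le1\}.$$
Hörmander's pointwise Weyl law [Hö] states that, uniformly in $x$ and $\lambda\ge1$,
$$K_{E_{[0,\lambda]}}(x)=(2\pi)^{-d}\,\frac{|S^{d-1}|}{d}\,\lambda^d+O(\lambda^{d-1}).\tag{4}$$

**Proposition 7.** *Let $\lambda\ge1$, and let $F$ be any subspace of $E_{[0,\lambda]}$ with $K_F\le\kappa$ on $M$. Then $\beta(F)^2\le C\kappa\log(2+\lambda^d/\kappa)$.*

*Proof.* Let $\varphi\in C_c^\infty(\mathbb R)$ equal $1$ on $[0,1]$. The operator $\varphi(-\lambda^{-2}\Delta)$ is the identity on $F$. It is a semiclassical pseudodifferential operator of order $-\infty$ [BGT, §2], so its kernel satisfies
$$|k(x,y)|+\lambda^{-1}|\nabla_xk(x,y)|\le C\lambda^d(1+\lambda\operatorname{dist}(x,y))^{-d-1}.$$
For $u\in F$ this gives $\|\nabla u\|_\infty\le C\lambda\|u\|_\infty$ and $|u(x)|^2\le C\int|k(x,y)||u(y)|^2dy$. For a maximal $c/\lambda$-separated set $(x_i)$, with $c$ small, we deduce
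$$\|u\|_\infty\le2\max_i|u(x_i)|,\qquad\sum_i|u(x_i)|^2\le C\lambda^d\|u\|_2^2.$$
Now apply (3). ∎

By (4), Proposition 7 already gives bounded bases for the dyadic spaces of [BL, Théorème 1]. For $W=\lambda^a$ with $a<1$ it only recovers (1), so thin windows need a further argument.

## 5. Proof of Theorem 1

Fix the notation
$$h=\lambda^{-1},\quad\ell=\log\lambda,\quad W=s\ell,\quad\tau=\frac{\log2s}{s},\quad L=h^{-1/3},\quad D=(2\pi)^{-d}WL^{d-1}.$$
Let $E=E_{(\lambda,\lambda+W]}$ and $N=\dim E$, and let $\Pi$ be the corresponding spectral projector. For large $\lambda$ and $1\le s\le\ell^3$, (4) gives
$$K_E(x)=(2\pi)^{-d}|S^{d-1}|\lambda^{d-1}(W+O(1)),\qquad N\asymp W\lambda^{d-1}.\tag{5}$$
The following proposition is proved in Section 6.

**Proposition 8.** *There are constants $s_0,\lambda_0,C$ with the following property. For $\lambda\ge\lambda_0$ and $s_0\le s\le\ell^3$, there are at most $CN/D$ finite-dimensional spaces $F_\alpha\subset C^\infty(M;\mathbb R)$ such that:*

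*(i) $\beta(F_\alpha)\le C\sqrt D$.*

*(ii) For unit vectors $f\in F_\alpha$ and $f'\in F_{\alpha'}$ with $\alpha\ne\alpha'$, we have $\|f-\Pi f\|_\infty\le h^{10d}$ and $|\langle f,f'\rangle|\le h^{10d}$.*

*(iii) $\sum_\alpha K_{F_\alpha}(x)\ge K_E(x)-C\tau N$ for all $x\in M$.*

We deduce Theorem 1, first in the range of the proposition.

**Exact orthogonalization.** By (i) and the bound $\|f\|_\infty\ge c\|f\|_2$, we have $n_\alpha:=\dim F_\alpha\le CD$. List optimal bases of all the $F_\alpha$ as $f_1,\dots,f_{N'}$. For large $\lambda$, both $N'$ and the $\|f_k\|_\infty$ are at most $h^{-d}$.

By (ii), the Gram matrix $\mathsf G$ of the $\Pi f_k$ is $I+O(h^{9d})$ in the $\ell^\infty\to\ell^\infty$ norm. By the power series, so is $\mathsf G^{-1/2}$. The functions
$$\tilde f_k=\sum_l(\mathsf G^{-1/2})_{kl}\,\Pi f_l$$
are orthonormal in $E$, and $\|\tilde f_k-f_k\|_\infty=O(h^{8d})$. They span mutually orthogonal spaces $\tilde F_\alpha\subset E$ of dimension $n_\alpha$, with $\beta(\tilde F_\alpha)\le C\sqrt D$.

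Let $F=\bigoplus\tilde F_\alpha$ and $R=E\ominus F$. By (iii), $K_R\le C\tau N$. Integrating over $M$ and enlarging $s_0$, we get $\dim F\ge N/2$.

**The space $F$.** Choose $C_1$ so that there are at most $C_1N/D$ indices and all $n_\alpha\le C_1D$. Call $\alpha$ *large* if $n_\alpha\ge D/(4C_1)$. The other indices contribute at most $N/4$ to $\dim F$, so at least $N/(4C_1D)$ indices are large.

We can therefore divide the indices into groups of bounded size, each containing a large index. The sum of the $\tilde F_\alpha$ in a group has dimension at least $cD$. By Lemma 4 it has $\beta\le C\sqrt D$, so it has an orthonormal basis bounded by a constant. Hence $\beta(F)\le C\sqrt N$.

**The remainder.** Since $R\subset E_{[0,2\lambda]}$, Proposition 7 gives $\beta(R)^2\le C\tau N\log\lambda$. By Lemma 4,
$$\beta(E)\le C\sqrt N\,\big(1+\sqrt{\tau\log\lambda}\big),$$
which is the required bound.

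**The remaining ranges.** Let $\lambda\ge\lambda_0$, with $\lambda_0$ large. For $1\le s\le s_0$, use Proposition 7 and (5).

For $s>\ell^3$, divide the window into intervals $(\mu,\mu+W']$ with $\log^3\mu\le W'\le\log^4\mu$. To do so, take successive steps of length $\log^3\mu$ and attach the final incomplete step to its predecessor. Each piece has a uniformly bounded basis by the case already proved. Take the union of these bases.

Finally, consider an interval starting below $\lambda_0$, including the intervals $[0,\lambda]$. If it ends below $2\lambda_0$, use the eigenfunctions themselves. Otherwise use them up to $\lambda_0$ and divide the rest as above. ∎

## 6. Proof of Proposition 8

The idea is as follows. A function whose frequencies lie close to one solution of the eikonal equation is an oscillating factor times a band-limited envelope. The envelope can be sampled without loss, so Theorem 2 applies to it with no logarithm.

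Put $\rho=h^{1/10}$ and $\varepsilon=h^p$. The large integer $p$ depends only on $d$ and is chosen in §6.6. A quantity is *negligible* if it is $O(h^{p-c_d})$ with an exponent $c_d$ independent of $p$. Implied constants may depend on $p$. Throughout, $\lambda$ is large and $s_0\le s\le\ell^3$.

### 6.1 WKB solutions

Given a point of the unit cosphere bundle $S^*M$, choose coordinates in which it is $(0,dx_1)$ and $g(0)=I$. For small $\eta=(\eta_1,\eta')\in\mathbb R^d$, solve the noncharacteristic problem
$$|d_x\phi|_g^2=1+2\eta_1,\qquad\phi|_{x_1=0}=x'\cdot\eta',\qquad\partial_{x_1}\phi>0.$$
Since $d_x\phi(0,\eta)=(\sqrt{1+2\eta_1-|\eta'|^2},\eta')$, we have $\partial_x\partial_\eta\phi(0,0)=I$. Restrict to small balls $U,V$ about $0$, such that $\phi$ is smooth near $\bar U\times\bar V$ and $\|\partial_x\partial_\eta\phi-I\|\le1/2$ there. Then $x\mapsto y=\partial_\eta\phi$ and $\eta\mapsto d_x\phi$ are uniformly bi-Lipschitz. Put
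$$J=\det(\partial_x\partial_\eta\phi)/\sqrt{\det g},\qquad\text{so that }dy=J\,d\mathrm{vol}.$$

Differentiating the eikonal equation in $\eta$ shows that $\nabla\phi=\partial/\partial y_1$. Hence $\operatorname{div}(J\nabla\phi)=0$, which says that $J^{1/2}$ solves the first transport equation. Solve the higher transport equations along $\nabla\phi$ and sum asymptotically, as in [DS, Ch. 2]. We obtain $a=J^{1/2}+O(h)$, bounded in $C^\infty$, such that
$$w_\eta=a\,e^{i\phi/h},\qquad(-h^2\Delta-1-2\eta_1)w_\eta=O(h^\infty)\tag{6}$$
uniformly on $U\times V$.

The map $\iota(x,\nu)=(x,d_x\phi(x,(0,\nu)))$, with $\nu\in\mathbb R^{d-1}$ small, is a chart of $S^*M$. Euclidean measure on $T_x^*M$ is $J\,d\eta$, and $\eta_1=(|\xi|^2-1)/2$. So the surface measure on the fibre $S_x^*M$ is
$$dS_x=J(x,(0,\nu))\,d\nu.\tag{7}$$

### 6.2 A partition of $S^*M$

In each chart take $Q=\iota\{|x|_1+|\nu|_1<r\}$, where $|\cdot|_1$ is the $\ell^1$ norm and $r$ is so small that $\bar Q$ lies in the chart. This shape is chosen because its faces are transversal to the fibres. Write $-(x,\xi)=(x,-\xi)$. Since $\partial_{x_1}\phi>0$, the sets $Q$ and $-Q$ are disjoint.

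Cover $S^*M$ by finitely many such sets $Q_j$, and index the associated data by $j$. Put
$$\Omega_j=Q_j\setminus\bigcup_{i<j}(\bar Q_i\cup-\bar Q_i),\qquad\Gamma=\bigcup_j(\partial Q_j\cup-\partial Q_j).$$
The open sets $\pm\Omega_j$ are pairwise disjoint, cover $S^*M\setminus\Gamma$, and have boundaries in $\Gamma$.

Let $\delta(z)=\operatorname{dist}(z,\Gamma)$, for a Riemannian metric on $S^*M$ invariant under $z\mapsto-z$. Then
$$S_x\{z\in S_x^*M:\delta(z)<t\}\le Ct\qquad(x\in M,\ t>0).\tag{8}$$
Indeed, for small $t$, a point within $t$ of $\partial Q_j$ satisfies $\big||x|_1+|\nu|_1-r_j\big|\le Ct$. For each fixed $x$, this confines $\nu$ to a set of measure $O(t)$.

Our indices are the pairs $\alpha=(j,\nu)$ with $\nu\in hL\,\mathbb Z^{d-1}$ and $|\nu|_1<r_j$. Their number is $O((hL)^{1-d})=O(N/D)$. Put $\eta_\alpha=(0,\nu)$ and
$$z_\alpha(x)=\iota_j(x,\nu),\qquad y_\alpha(x)=\partial_\eta\phi_j(x,\eta_\alpha),\qquad J_\alpha(x)=J_j(x,\eta_\alpha),$$
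$$X_\alpha=\{x\in U_j:z_\alpha(x)\in\Omega_j,\ \delta(z_\alpha(x))>\rho\},\qquad Y_\alpha=y_\alpha(X_\alpha).$$
Fix $\chi_j\in C_c^\infty(U_j;[0,1])$ equal to $1$ near $\{|x|_1\le r_j\}$. There is a fixed $t_0\in(0,1]$ such that $y_\alpha(\operatorname{supp}d\chi_j)$ is at distance at least $2t_0$ from $Y_\alpha$.

### 6.3 The envelopes

**Lemma 9.** *There is $A=A(p,d)$ with the following property. Let $0<r\le1$, and let $I$ be an open interval of length at most $L$. There is $\theta\in C_c(I;[0,1])$, equal to $1$ at the points of $I$ at distance at least $A\ell/r$ from its ends, such that*
$$\|\hat\theta\|_{L^q(|t|>r)}\le h^d\varepsilon^2\qquad(q=1,2).$$

*Proof.* Let $n=\lceil(2p+d+1)\ell\rceil$. Shorten $I$ by $2en/r$ at each end; if nothing is left, take $\theta=0$. Otherwise convolve the indicator of the shortened interval with $n$ copies of the uniform probability on $[-e/r,e/r]$. The result equals $1$ at distance at least $3en/r$ from the ends. It satisfies $|\hat\theta(t)|\le L\,(r/(e|t|))^n$, so both norms are at most $Le^{-n}\le h^d\varepsilon^2$. ∎

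Take $s_0>2A/t_0$ and put
$$\mathcal B=[A\ell/t_0,\ W-A\ell/t_0]\times\big[-\tfrac12(1-\rho)L,\ \tfrac12(1-\rho)L\big]^{d-1}.$$
Let $\mathcal P$ be the space of $G\in L^2(\mathbb R^d;\mathbb C)$ with $\operatorname{supp}\hat G\subset\mathcal B$. Such $G$ satisfy
$$\|G\|_\infty\le(2\pi)^{-d}\|\hat G\|_1\le\sqrt D\,\|G\|_2.$$

The compression to $\mathcal P$ of multiplication by $\mathbf 1_{Y_\alpha}$ is a compact self-adjoint operator with spectrum in $[0,1]$. Let $\mathcal G_\alpha$ be the span of its eigenvectors with eigenvalue at least $1-\varepsilon^2$. By the spectral theorem,
$$\|G\|_{L^2(Y_\alpha^c)}\le\varepsilon\|G\|_2\quad(G\in\mathcal G_\alpha),\qquad\operatorname{dist}(G,\mathcal G_\alpha)\le\varepsilon^{-1}\|G\|_{L^2(Y_\alpha^c)}\quad(G\in\mathcal P).\tag{9}$$

Put $G^*=|G|*m_L$, where $m_L(y)=L^d(1+L|y|)^{-5p-d-1}$. Then $\|G^*\|_q\le C\|G\|_q$. Fix $\vartheta\in C_c^\infty(\mathbb R^d)$ equal to $1$ on $[-1,1]^d$. For $G\in\mathcal P$ we have $\hat G=\vartheta(\cdot/L)\hat G$, and hence $|G|\le CG^*$.

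For a unit vector $G\in\mathcal G_\alpha$ and any fixed $c>0$,
$$G^*(y)\text{ is negligible when }\operatorname{dist}(y,Y_\alpha)\ge c\rho.\tag{10}$$
Indeed, by (9) the part of $G$ outside $Y_\alpha$ contributes at most $C\varepsilon L^{d/2}$. The part inside contributes at most $\|m_L\|_{L^2(|y|\ge c\rho)}\le CL^{d/2}(L\rho)^{-5p}$, and $L\rho=h^{-7/30}$.

### 6.4 Transfer to the manifold

For $G\in\mathcal P$ define
$$T_\alpha G(x)=\chi_j(x)\,(2\pi)^{-d}\int w_{j,\eta_\alpha+h\zeta}(x)\,\hat G(\zeta)\,d\zeta.$$

**Lemma 10.** *Suppose $b(x,\eta)$ and each of its $\eta$-derivatives are bounded uniformly in $x$, $\eta$ and $h$. For $G\in\mathcal P$ and $x\in U_j$,*
$$(2\pi)^{-d}\!\int(be^{i\phi_j/h})(x,\eta_\alpha+h\zeta)\,\hat G(\zeta)\,d\zeta=(be^{i\phi_j/h})(x,\eta_\alpha)\,G(y_\alpha(x))+O\big(h^{1/3}G^*(y_\alpha(x))\big).$$

*Proof.* Write
$$h^{-1}\phi_j(x,\eta_\alpha+hLu)=h^{-1}\phi_j(x,\eta_\alpha)+Lu\cdot y_\alpha(x)+R_x(u).$$
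On $\operatorname{supp}\vartheta$, the function $R_x$ and all its derivatives are $O(hL^2)=O(h^{1/3})$. The same then holds for
$$q_x(u)=\vartheta(u)\big[b(x,\eta_\alpha+hLu)e^{iR_x(u)}-b(x,\eta_\alpha)\big].$$
Up to a unimodular factor, the error is obtained by applying the Fourier multiplier $q_x(\zeta/L)$ to $G$ and evaluating at $y_\alpha(x)$. The convolution kernel of this multiplier is $O(h^{1/3}m_L)$. ∎

In particular,
$$T_\alpha G=\chi_j\Big[e^{i\phi_j(\cdot,\eta_\alpha)/h}J_\alpha^{1/2}\,G\circ y_\alpha+O\big(h^{1/3}G^*\circ y_\alpha\big)\Big].\tag{11}$$
Using $dy_\alpha=J_\alpha\,d\mathrm{vol}$ and (9), we get
$$\|T_\alpha G\|_q\le C\|G\|_q\quad(G\in\mathcal P,\ q=2,\infty),\qquad\|T_\alpha G\|_2=(1+O(h^{1/3}))\|G\|_2\quad(G\in\mathcal G_\alpha).\tag{12}$$

### 6.5 Orthogonality and spectral localization

**Lemma 11.** *Let $G\in\mathcal G_\alpha$ and $G'\in\mathcal G_{\alpha'}$ be unit vectors. Then $\int T_\alpha G\,\overline{T_{\alpha'}G'}$ is negligible if $\alpha\ne\alpha'$, and $\int T_\alpha G\;T_{\alpha'}G'$ is always negligible.*

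*Proof.* Write $\alpha'=(j',\nu')$. Expand both factors as integrals over $\eta=\eta_\alpha+h\zeta$ and $\tilde\eta=\eta_{\alpha'}+h\tilde\zeta$. The norms $\|\hat G\|_1$ and $\|\hat G'\|_1$ are $O(\sqrt D)$, so it suffices to bound the integrals in $x$ by $O(h^\infty)$.

Consider the first integral with $j=j'$ and $\nu\ne\nu'$. By the choice of $\mathcal B$, $|\eta-\tilde\eta|\ge hL\rho$. The function
$$\big(\phi_j(\cdot,\eta)-\phi_j(\cdot,\tilde\eta)\big)/|\eta-\tilde\eta|$$
is bounded in $C^\infty$, and its gradient is bounded below. By nonstationary phase, the $x$-integral is $O((L\rho)^{-\infty})=O(h^\infty)$.

In the remaining cases we first insert cutoffs. For small fixed $c$, take $\psi_\alpha$ equal to $1$ within $c\rho$ of $X_\alpha$, supported within $3c\rho$ of it, and with derivatives of order $k$ of size $O(\rho^{-k})$. By (10) and (11), $(1-\psi_\alpha)T_\alpha G$ is negligible. So we may replace $T_\alpha G$ by $\psi_\alpha T_\alpha G$, and likewise for $\alpha'$.

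On $\operatorname{supp}\psi_\alpha$ we have $z_\alpha(x)\in\Omega_j$ and $\delta(z_\alpha(x))\ge\rho/2$. Use the upper sign for the first integral and the lower sign for the second. On the common support, $z_\alpha(x)$ and $\pm z_{\alpha'}(x)$ lie in different members of the partition, so they are at least $\rho/2$ apart. Since $hL\ll\rho$,
$$|d_x\phi_j(x,\eta)\mp d_x\phi_{j'}(x,\tilde\eta)|\ge c'\rho.$$
Each integration by parts gains a factor $O(h\rho^{-2})=O(h^{4/5})$, so the $x$-integral is $O(h^\infty)$. ∎

**Lemma 12.** *For a unit vector $G\in\mathcal G_\alpha$, the norm $\|(1-\Pi)T_\alpha G\|_2$ is negligible.*

*Proof.* Let $P=(-h^2\Delta-1)/(2h)$. Put $G_t(y)=G(y_1-t,y')$ and $v(t)=T_\alpha G_t$, so that $\hat G_t=e^{-it\zeta_1}\hat G$. By (6), $(P-\zeta_1)w_{j,\eta_\alpha+h\zeta}=O(h^\infty)$. Hence
$$(P-i\partial_t)v(t)=(2\pi)^{-d}\int[P,\chi_j]w_{j,\eta_\alpha+h\zeta}\ \hat G_t(\zeta)\,d\zeta+O(h^\infty).$$
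Here $[P,\chi_j]w_{j,\eta}=be^{i\phi_j/h}$, where $b$ is bounded in $C^\infty$ and vanishes for $x\notin\operatorname{supp}d\chi_j$. By Lemma 10, (10) and the choice of $t_0$, the right side is negligible for $|t|\le t_0$. By Duhamel's formula, $\|e^{-itP}v(0)-v(t)\|_2$ is negligible for $|t|\le t_0$. By (12), this norm is bounded for all $t$.

Take $\theta$ from Lemma 9 with $I=(0,W)$ and $r=t_0$. Since $\theta(\zeta_1)=1$ on $\mathcal B$,
$$\theta(P)v(0)-v(0)=\frac1{2\pi}\int\hat\theta(-t)\big(e^{-itP}v(0)-v(t)\big)\,dt.$$
This is negligible in $L^2$: use $|\hat\theta|\le W$ for $|t|\le t_0$, and Lemma 9 for $|t|>t_0$.

The eigenvalue of $P$ on $e_k$ is $(\omega_k^2-\lambda^2)/(2\lambda)$. If it lies in $(0,W)$, then $\lambda<\omega_k<\lambda+W$. Thus $(1-\Pi)\theta(P)=0$, and the lemma follows. ∎

### 6.6 The spaces $F_\alpha$, and properties (i) and (ii)

Define
$$F_\alpha=\{\sqrt2\operatorname{Re}T_\alpha G:G\in\mathcal G_\alpha\}.$$
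By (12) and Lemma 11, $f=\sqrt2\operatorname{Re}T_\alpha G$ satisfies $\|f\|_2=(1+O(h^{1/3}))\|G\|_2$. So $G\mapsto f$ is a real-linear bijection.

*Proof of (ii).* By Lemmas 11 and 12, $\langle f,f'\rangle$ and $\|(1-\Pi)f\|_2$ are negligible. Differentiation under the integral gives $\|f\|_{H^{2d}}\le Ch^{-2d}\sqrt D$. The projector $1-\Pi$ commutes with $\Delta$. Sobolev embedding and interpolation therefore give
$$\|(1-\Pi)f\|_\infty\le C\|(1-\Pi)f\|_{H^d}\le C\|(1-\Pi)f\|_2^{1/2}\|f\|_{H^{2d}}^{1/2}.$$
Fix $p$ large in terms of $d$. Then (ii) holds for large $\lambda$.

*Proof of (i).* Let $\Lambda=d^{-1}(W^{-1}\mathbb Z\times L^{-1}\mathbb Z^{d-1})$. For $G\in\mathcal P$, Bernstein's inequality gives $\|\partial_1G\|_\infty\le W\|G\|_\infty$ and $\|\partial_kG\|_\infty\le L\|G\|_\infty$ for $k\geq2$. Together with Parseval's identity for Fourier series, this yields
$$\|G\|_\infty\le2\sup_{y\in\Lambda}|G(y)|,\qquad\sum_{y\in\Lambda}|G(y)|^2=d^dWL^{d-1}\|G\|_2^2.$$
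By (12), $\|f\|_\infty\le C\|G\|_\infty$. So (3) applies, with $B=CD$, to the functionals $f\mapsto\operatorname{Re}G(y)$ and $f\mapsto\operatorname{Im}G(y)$, $y\in\Lambda$. This gives (i).

### 6.7 Property (iii)

Suppose $z_\alpha(x)\in\Omega_j$ and $\delta:=\delta(z_\alpha(x))\ge C_2/s$, where $C_2$ is a large constant. Then $\delta>2\rho$, and $X_\alpha$ contains a ball about $x$ of radius comparable to $\delta$. Hence $Y_\alpha$ contains the cube $y+[-r,r]^d$, where $y=y_\alpha(x)$ and $r=c\delta\le1$.

Apply Lemma 9 with this $r$ to each side of $\mathcal B$. Let $\Theta(\zeta)$ be the product of the resulting cutoffs, and define $G_0\in\mathcal P$ by $\hat G_0=e^{-iy\cdot\zeta}\Theta$. Since $W=s\ell\le L$ and $\rho\le1/s$,
$$G_0(y)=(2\pi)^{-d}\int\Theta\ \ge\ D\Big(1-\frac C{s\delta}\Big),\qquad\|G_0\|_2^2=(2\pi)^{-d}\int\Theta^2\le G_0(y).$$
The $L^2$ norm of $G_0$ outside the cube is at most $Ch^d\varepsilon^2L^{d/2}\le\varepsilon^2$. By (9), the orthogonal projection $G$ of $G_0$ onto $\mathcal G_\alpha$ satisfies $\|G-G_0\|_2\le\varepsilon$. Therefore $\|G-G_0\|_\infty\le\varepsilon\sqrt D$, and
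$$|G(y)|\ge\sqrt D\Big(1-\frac C{s\delta}\Big)\|G\|_2>0.$$

Multiply $G$ by a unimodular constant so that $T_\alpha G(x)\ge0$, and test $K_{F_\alpha}(x)$ with $\sqrt2\operatorname{Re}T_\alpha G$. By (11) and $h^{1/3}\le C/(s\delta)$, there is $C_3\ge C_2$ with
$$K_{F_\alpha}(x)\ge2D\,J_\alpha(x)\,(\mathbf 1_{\Omega_j}\Psi)(z_\alpha(x)),\qquad\Psi(z)=\Big(1-\frac{C_3}{s\,\delta(z)}\Big)_+.\tag{13}$$
Here $\Psi=0$ on $\Gamma$. Inequality (13) holds for every $x\in U_j$, because its right side vanishes in the cases not considered.

The function $\Psi$ is even and vanishes near $\Gamma$. Each $\mathbf 1_{\Omega_j}\Psi$ is Lipschitz with constant $O(s)$. By (7), the sum of (13) over $\nu$ is a Riemann sum of mesh $hL$ for an integral over $\Omega_j\cap S_x^*M$. On summing over $j$, the factor $2$ accounts for the sets $-\Omega_j$. Since $D(hL)^{1-d}=(2\pi)^{-d}W\lambda^{d-1}$, we obtain
$$\sum_\alpha K_{F_\alpha}(x)\ge(2\pi)^{-d}W\lambda^{d-1}\Big(\int_{S_x^*M}\Psi\,dS_x-CshL\Big).$$
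By (8),
$$\int_{S_x^*M}(1-\Psi)\,dS_x=\int_0^1S_x\Big\{\delta<\frac{C_3}{su}\Big\}\,du\le C\int_0^1\min\Big(1,\frac1{su}\Big)du\le C\tau.$$
Both $shL$ and $1/W$ are $O(\tau)$. Comparison with (5) proves (iii). This completes the proofs of Proposition 8 and Theorem 1. ∎

## References

[AS] E. Akbas, S. Sra, *Boolean small-ball inequalities for discrepancy theory*, arXiv:2609.20785.

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[BL] N. Burq, G. Lebeau, *Injections de Sobolev probabilistes et applications*, Ann. Sci. Éc. Norm. Supér. 46 (2013). Theorem numbers refer to the 2011 arXiv version.

[Bo] J. Bourgain, *Applications of the spaces of homogeneous polynomials to some problems on the ball algebra*, Proc. Amer. Math. Soc. 93 (1985); *On uniformly bounded bases in spaces of holomorphic functions*, Amer. J. Math. 138 (2016).

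[BrL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).

[CH] Y. Canzani, B. Hanin, *High frequency eigenfunction immersions and supremum norms of random waves*, arXiv:1406.2309.

[DR] F. Dai, J. Ran, *Uniformly bounded real orthonormal bases of spherical harmonics and spherical polynomials*, arXiv:2612.12442.

[DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.

[GFL] S. Guo, E. X. Fang, J. Lu, *Vector balancing via directional total variation*, arXiv:2609.11189.

[GFR] F. Gonçalves, J. P. Ferreira, M. Radziwiłł, *Uniformly bounded orthonormal bases of homogeneous polynomials on the complex sphere*, arXiv:2610.14160.

[Gl] E. D. Gluskin, *Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces*, Math. USSR-Sb. 64 (1989).

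[Hö] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).

[HWZZ] M. He, P. Wang, F. Zhang, Z. Zhu, *Uniformly bounded real spherical harmonic bases in dimensions three and higher*, arXiv:2611.41316.

[La] H. J. Landau, *Necessary density conditions for sampling and interpolation of certain entire functions*, Acta Math. 117 (1967).

[MO] J. Marzo, J. Ortega-Cerdà, *Uniformly bounded orthonormal polynomials on the sphere*, arXiv:1405.5417.

[OP] R. I. Ovsepian, A. Pełczyński, *On the existence of a fundamental total and bounded biorthogonal sequence in every separable Banach space, and related constructions of uniformly bounded orthonormal systems in $L^2$*, Studia Math. 54 (1975).

[Sh] B. Shiffman, *Uniformly bounded orthonormal sections of positive line bundles on complex manifolds*, arXiv:1404.1508.

[Sp] J. Spencer, *Six standard deviations suffice*, Trans. Amer. Math. Soc. 289 (1985).

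[WZZ] P. Wang, F. Zhang, Z. Zhu, *Rudin's problem on uniformly bounded homogeneous orthonormal bases*, arXiv:2610.29946.
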